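\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tcolorbox}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\En{\mathcal{E}}
\newcommand\Alg{\mathcal{A}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\title{On the structure of zonoids whose polars are zonoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a finite dimensional normed space and its dual are both isometric to subspaces of $L_1$, then the space has a $(1+\eps)$-Euclidean subspace of codimension at most $\eps^{-2+o(1)}$, whatever its dimension. The exponent $2$ is optimal. In high dimensions the unit ball coincides with an ellipsoid up to a vanishing fraction of its volume.
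\end{abstract}

\section*{Introduction}
This paper determines how much of Grothendieck's characterization of Hilbert space survives in the isometric theory of finite dimensional spaces. An \emph{$L_1$-subspace} is a normed space that is linearly isometric to a subspace of some $L_1(\mu)$. We call $X$ a \emph{bi-$L_1$ space} if $X$ and $X^*$ are both $L_1$-subspaces. In finite dimensions this means that the unit ball and its polar are both zonoids. We write $d(X)$ for the Banach--Mazur distance from $X$ to Hilbert space.

\medskip

By Grothendieck's theorem, every bi-$L_1$ space satisfies $d(X)\le K_G$, where $\pi/2<K_G<1.79$ (\cite{Grothendieck}; \cite{Pisier}, Corollary~2.7). Grothendieck asked whether $d(X)=1$, and Bolker conjectured this for finite dimensions $n\geq3$ (\cite{Bolker}). Schneider found counterexamples by perturbing the Euclidean ball (\cite{Schneider}), and Lonke found non-smooth ones (\cite{Lonke97}). Schneider then asked whether $d(X)\to1$ as $\dim X\to\infty$ (\cite{AIM}, Problem~1.02).

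Recently Ryabogin and Zvavitch answered this question, and Grothendieck's question in infinite dimensions, in the negative (\cite{RZ}). They proved that the span in $L_1$ of the constants and a Gaussian Hilbert space is a bi-$L_1$ space, as Lonke had conjectured (\cite{Lonke26}). Its distance to Hilbert space is about $1.10$ in every dimension $n\geq 2$. This example is very special: it is rotationally symmetric, and it contains a Euclidean hyperplane. We show that, up to $\eps$ and a bounded number of dimensions, \emph{every} example has these two features.

\medskip

The main result of Section~2 is that every finite dimensional bi-$L_1$ space has a $(1+\eps)$-complemented subspace $Y$ with
\begin{equation}\label{intro}
d(Y)\le1+\eps,\qquad \operatorname{codim}Y\le C\eps^{-2}\log^{5/2}(1/\eps).
\end{equation}
Here $0<\eps\le1/2$ and $C$ is an absolute constant. Call a space \emph{irreducible} if no nontrivial subspace is invariant under all its linear isometries. Spaces with enough symmetries, such as those with a $1$-symmetric basis, are irreducible. For this class the answer to Schneider's question turns out to be affirmative: $d(X)\le1+Cn^{-1/2}\log^{5/4}n$. The estimate (\ref{intro}) also holds for infinite dimensional spaces with a monotone basis.

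\medskip

In Section~3 we prove that every finite dimensional bi-$L_1$ space is $(1+\eps)$-isomorphic to the span in $L_1$ of boundedly many random variables and an independent Gaussian Hilbert space. We also show that Schneider's question has an affirmative answer, with no symmetry assumption, when distance is measured by volume. If $Z\subset\R^n$ and its polar $Z^\circ$ are zonoids, then after a linear change of coordinates
\[
\frac{\vol(Z\,\triangle\,B_2^n)}{\vol(B_2^n)}\le Cn^{-1/8},\qquad
\frac{\vol(Z)\vol(Z^\circ)}{\vol(B_2^n)^2}\ge1-Cn^{-1/4}.
\]
Note that no $n$-th roots are taken. In addition, the bound $K_G$ improves to $\pi/2+o(1)$.

\medskip

Section~4 contains an example showing that the exponent $2$ in (\ref{intro}), and the exponent $1/2$ for irreducible spaces, are optimal. It comes from a version of Schneider's perturbation method in which the constants do not depend on the dimension.

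\medskip

Scalars are real, except for auxiliary functions in Section~4. The letters $c,C$ denote positive absolute constants that may change from line to line, and the constants implied by $O(\cdot)$ are absolute.

\section{Basic properties of bi-$L_1$ norms}

We write $|\cdot|$ for the Euclidean norm of a vector and for the Hilbert--Schmidt norm of a matrix or tensor. Throughout, $g$ is a standard Gaussian variable, $G$ is a standard Gaussian vector in $\R^n$, and $\kappa=\sqrt{\pi/2}$, so that $\kappa\E|g|=1$.

Let $\|\cdot\|$ be a bi-$L_1$ norm on $\R^n$, with dual norm $\|\cdot\|_*$. The L\'evy representations of the two norms (\cite{SchneiderBook}, Section~3.5) can be written as
\[
\|x\|=a\kappa\,\E|\ip x\xi|,\qquad \|y\|_*=a'\kappa\,\E|\ip y\eta|,
\]
where $a,a'>0$ and $\xi,\eta$ are random vectors with $|\xi|=|\eta|=\sqrt n$. We take $\xi,\eta,g,G$ independent. For every symmetric matrix $T$,
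\begin{equation}\label{gaussmean}
\E\|TG\|=a\,\E|T\xi|,\qquad \E\|TG\|_*=a'\,\E|T\eta|.
\end{equation}
We call the norm \emph{balanced} if it has such representations with $a=a'$ and
\[
\E\,\xi\otimes\xi=\E\,\eta\otimes\eta=:K.
\]
Then $\tr K=n$, and the dual norm is balanced too. The first lemma uses the extremal problem behind the $\ell$-position of Figiel and Tomczak-Jaegermann (\cite{FT}).

\begin{tcolorbox}
\begin{lemma}\label{position}
Every $n$-dimensional bi-$L_1$ space is isometric to $\R^n$ with a balanced norm. If the space is irreducible, the norm can be chosen so that all its linear isometries are orthogonal.
\end{lemma}
\end{tcolorbox}
\begin{proof}
The function $T\mapsto\E\|TG\|\,\E\|(T^{-1})^tG\|_*$ on $GL(n)$ is invariant under scaling, and is at least a positive multiple of $|T||T^{-1}|$. Hence it attains its minimum. After a change of coordinates the minimum is at $I$, and after scaling the norm, $a=a'$. Take $T=e^{tS}$ with $S$ symmetric, use (\ref{gaussmean}), and differentiate at $t=0$. This gives $\E\ip{S\xi}\xi=\E\ip{S\eta}\eta$, as required.

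In the irreducible case, choose an invariant inner product, scale so that $a=a'$, and average the laws of $\xi$ and $\eta$ over the isometry group. Both second moment matrices then commute with the group, so both equal $I$.
\end{proof}

In the rest of Sections 1--3, norms on $\R^n$ are assumed to be balanced. Put $\rho=\ip\xi\eta/n$. If $\alpha,\beta$ are functions bounded by $1$ in absolute value, then $\|a\kappa\E\alpha(\xi)\xi\|_*\le1$ and $\|a\kappa\E\beta(\eta)\eta\|\le1$. Pairing these two vectors yields
\begin{equation}\label{basic}
\kappa^2\,\E\big[n\rho\,\alpha(\xi)\beta(\eta)\big]\le a^{-2}.
\end{equation}
We first combine this with Grothendieck's arcsine identity. As in Rietz's treatment of positive definite matrices (\cite{Rietz}), the nonlinear terms have a favourable sign.

\begin{tcolorbox}
\begin{proposition}\label{first}
Every balanced norm satisfies
\begin{equation}\label{sandwich}
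1+\frac{|K-I|^2}{n}+\frac n6\,\E\rho^4\le a^{-2}\le\frac{n}{(\E|G|)^2}\le\Big(1-\frac1{2n}\Big)^{-1}.
\end{equation}
If $P$ is an orthogonal projection of rank $r\ge1$, then
\begin{equation}\label{shell}
|\tr(PK)-r|\le\tfrac12,\qquad \E\big||P\xi|^2-r\big|\le4\sqrt r.
\end{equation}
\end{proposition}
\end{tcolorbox}
\begin{proof}
Apply (\ref{basic}) to $\alpha=\sgn\ip G\xi$ and $\beta=\sgn\ip G\eta$, and average over $G$. Since $\kappa^2\E_G\,\alpha\beta=\arcsin\rho$, we get $n\E\rho\arcsin\rho\le a^{-2}$. Now $\rho\arcsin\rho\ge\rho^2+\rho^4/6$ and $n\E\rho^2=\tr K^2/n=1+|K-I|^2/n$. This proves the first inequality, and in particular $a\le1$.

Watson's inequality $\Gamma(x+1)^2\ge(x+\frac14)\Gamma(x+\frac12)^2$, valid for $x\ge0$ (\cite{Watson}), gives $(\E|PG|)^2\ge r-\frac12$. From $|z|^2\le\|z\|\|z\|_*$, the Cauchy--Schwarz inequality and (\ref{gaussmean}),
\[
r-\tfrac12\le(\E|PG|)^2\le a^2\,\E|P\xi|\,\E|P\eta|\le\tr(PK).
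\]
The case $P=I$ completes the proof of (\ref{sandwich}). Applying the same estimate to $I-P$ gives $\tr(PK)\le r+\frac12$. Consequently
\[
\E(|P\xi|-\sqrt r)^2+\E(|P\eta|-\sqrt r)^2\le4r+1-4\sqrt{r(r-\tfrac12)}\le3.
\]
By Cauchy--Schwarz, $\E\big||P\xi|^2-r\big|\le\sqrt3\,(\sqrt{r+1/2}+\sqrt r)\le4\sqrt r$.
\end{proof}

In particular, $\tr(K-I)_+\le\frac12$ and $K\le\frac32I$. It follows that
\begin{equation}\label{equiv}
\tfrac12|x|\le\|x\|\le\kappa\ip{Kx}x^{1/2}\le2|x|,\qquad |\E\alpha(\xi)\xi|^2\le\tfrac32\E\alpha(\xi)^2
\end{equation}
for every $x$ and every bounded $\alpha$. The lower bound for $\|x\|$ comes from the upper bound for the dual norm.

\begin{tcolorbox}
\begin{lemma}\label{quadratic}
If $\Phi$ is a Borel function with values in the unit ball of a separable Hilbert space, then
\[
\big|\E\,\Phi(\xi)\otimes(\xi\otimes\xi-I)\big|\le C\sqrt{\log2n}.
\]
\end{lemma}
\end{tcolorbox}
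\begin{proof}
Suppose first that $\Phi$ is scalar, and put $S=\E\Phi(\xi)(\xi\otimes\xi-I)$. By (\ref{shell}), $|\tr(PS)|\le4\sqrt r$ for every orthogonal projection of rank $r$. Thus the $r$-th largest eigenvalue of each of $S$ and $-S$ is at most $4/\sqrt r$, and $|S|^2\le C\log2n$.

For a matrix $Q$, put $q_Q=\ip Q{\xi\otimes\xi-I}$. The scalar case gives $\E|q_Q|\le C\sqrt{\log2n}\,|Q|$. Now let $\Phi_j$ be the coordinates of a general $\Phi$, and let $Q_j$ be finitely many matrices with $\sum|Q_j|^2\le1$. With independent standard Gaussians $g_j$,
\[
\E\sum_j\Phi_jq_{Q_j}\le\E\Big(\sum_jq_{Q_j}^2\Big)^{1/2}=\kappa\,\E\big|q_{\sum g_jQ_j}\big|\le C\sqrt{\log2n}.
\]
Take the supremum over the $Q_j$.
\end{proof}

We now adjoin a Gaussian variable to each of the two spaces. Put $\psi(r,t)=\kappa\E|r+tg|$. Up to normalization this is the One Gaussian Norm of \cite{Lonke26}. For $t>0$,
\[
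\partial_r\psi=\kappa\E\sgn(r+tg),\qquad\partial_t\psi=\kappa\E\,g\sgn(r+tg)=e^{-r^2/2t^2}.
\]
Also $\psi(0,t)=|t|$ and $\E\psi(r+bg,t)=\psi(r,\sqrt{t^2+b^2})$. Define two norms on $\R^{n+1}$ by
\[
F(x,t)=\E\psi(\ip x\xi,t),\qquad F_*(y,s)=\E\psi(\ip y\eta,s).
\]
Thus $\|x\|=aF(x,0)$ and $\|y\|_*=aF_*(y,0)$. The next proposition says that the extended norms are almost dual to each other.

\begin{tcolorbox}
\begin{proposition}\label{duality}
Let $\delta=C_0\log(2n)/n$, with a sufficiently large absolute constant $C_0$. For all $x,y\in\R^n$ and $s,t>0$,
\[
{\rm(i)}\quad\ip xy+ts\le(1+\delta)F(x,t)F_*(y,s),
\]
\[
{\rm(ii)}\quad F_*(\nabla F(x,t))\le1+\delta.
\]
\end{proposition}
\end{tcolorbox}
\begin{proof}
The variable $\|x+tG/\sqrt n\|$ has mean $aF(x,t)$. Its variance is at most $4t^2/n$, by (\ref{equiv}) and the Gaussian Poincar\'e inequality. The same holds for the dual norm, so
\[
\ip xy+ts=\E\ip{x+tG/\sqrt n}{y+sG/\sqrt n}\le F(x,t)F_*(y,s)+4ts/n.
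\]
Since $t\le F(x,t)$ and $s\le F_*(y,s)$, this proves (i).

For (ii), expand in the orthonormal Hermite polynomials $H_j$:
\[
\kappa\sgn(\ip x\xi+tz)=\sum_{j\ge0}A_j(\xi)H_j(z),\qquad
\kappa\sgn(\ip y\eta+sz)=\sum_{j\ge0}B_j(\eta)H_j(z).
\]
Here $\sum A_j^2=\sum B_j^2=\kappa^2$, and
\[
\nabla F(x,t)=(\E A_0\xi,\E A_1),\qquad\nabla F_*(y,s)=(\E B_0\eta,\E B_1).
\]
Apply (\ref{basic}) to $\alpha=\sgn\ip{x+tG/\sqrt n}\xi$ and $\beta=\sgn\ip{y+sG/\sqrt n}\eta$, and average over $G$. Given $\xi$ and $\eta$, the variables $\ip G\xi/\sqrt n$ and $\ip G\eta/\sqrt n$ are standard Gaussians with correlation $\rho$. Hence, with $R=\sum_{j\ge1}A_jB_j\rho^{j-1}$,
\begin{equation}\label{hermite}
\ip{\E A_0\xi}{\E B_0\eta}+\E\,n\rho^2R\le a^{-2}\le1+\frac1n.
\end{equation}
We have $R=\ip{\Phi(\xi)}{\Psi(\eta)}$, where $\Phi=\bigoplus_{j\ge1}A_j\,(\xi/\sqrt n)^{\otimes(j-1)}$ and $\Psi$ is defined likewise. Both have norm at most $\kappa$. Moreover,
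\[
n\rho^2=1+\frac1n\ip{\xi\otimes\xi-I}{\eta\otimes\eta-I}.
\]
By independence and Lemma~\ref{quadratic}, $\E n\rho^2R=\E R+O(\log(2n)/n)$. Finally, (\ref{equiv}) and $\E\rho^2\le2/n$ give
\[
\E R=\E A_1\,\E B_1+\frac1n\ip{\E A_2\xi}{\E B_2\eta}+O(\E\rho^2)=\E A_1\,\E B_1+O(1/n).
\]
So (\ref{hermite}) implies $\ip{\nabla F(x,t)}{\nabla F_*(y,s)}\le1+\delta$. Choose $(y,s)=\nabla F(x,t)$, whose last coordinate is positive, and use Euler's identity for $F_*$.
\end{proof}

\section{How close to Euclidean is a bi-$L_1$ norm?}
\subsection*{Preliminaries}
A positive Borel measure $\sigma$ on $S^{n-1}$ will be called a \emph{Bessel measure} if
\[
\int\ip xu^2\,d\sigma(u)\le|x|^2\qquad(x\in\R^n).
\]
Its total mass is at most $n$. The basic example is the counting measure of an orthonormal system. Fix a Bessel measure $\sigma$. Since $\tr(K-I)_+\le\frac12$,
\begin{equation}\label{Kbad}
\sigma\{u:\ip{Ku}u>1+\theta\}\le\frac1{2\theta}\qquad(\theta>0).
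\end{equation}

Our tool for comparing $\ip u\xi$ with a Gaussian variable is the energy distance (\cite{SR}). If $U_1,U_2$ are independent integrable random variables, and primes denote independent copies, then
\[
2\E|U_1-U_2|-\E|U_1-U_1'|-\E|U_2-U_2'|=2\int_\R\big(\Prob(U_1\le r)-\Prob(U_2\le r)\big)^2dr.
\]
Let $V$ be a bounded random vector, independent of $\xi$ and $g$. Applying the identity conditionally on $\xi$, we get
\[
\begin{aligned}
\En(V,t)&:=2\E F(V,t)-\E F(V-V',0)-\sqrt2\,t\\
&\phantom{:}=2\kappa\,\E_\xi\int_\R\big(\Prob(\ip V\xi\le r\mid\xi)-\Prob(tg\le r)\big)^2dr.
\end{aligned}
\]
The quantity $\En_*$ is defined in the same way from $F_*$ and $\eta$. A \emph{test function of size $L$} is a bounded Lipschitz function $h\colon\R\to\R$ with $\|h'\|_{L_2(\R)}\le L$. It is allowed to depend measurably on $\xi$. For such a function, integration by parts and Cauchy--Schwarz give
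\begin{equation}\label{test}
\E_\xi\big|\E_Vh(\ip V\xi)-\E_gh(tg)\big|^2\le L^2\,\En(V,t).
\end{equation}

Next we normalize the directions. Put
\[
s_0=1/\sqrt2,\qquad\Omega=\{u\in S^{n-1}:\ip{Ku}u\le1.1\}.
\]
If $u\in\Omega$, then $1\le\|u\|\|u\|_*\le\frac\pi2\sqrt{1.1}\,\E|\ip u\xi|$, so $\E|\ip u\xi|>0.6$. By Cauchy--Schwarz,
\begin{equation}\label{PZ}
\Prob(|\ip u\xi|>0.01)\ge0.59^2/1.1>0.3>1-s_0.
\end{equation}
Hence there is a unique $\lambda=\lambda(u)>0$ with
\[
\partial_tF(\lambda u,1)=\E e^{-\lambda^2\ip u\xi^2/2}=s_0.
\]
It depends continuously on $u$. Moreover $c\le\lambda(u)\le C$, by $\E\ip u\xi^2\le1.1$ and (\ref{PZ}). Define
\[
x_u=\lambda(u)u,\qquad y_u=\nabla_xF(x_u,1)=\E\,\partial_r\psi(\ip{x_u}\xi,1)\,\xi,\qquad p(u)=\ip{x_u}{y_u}.
\]
By (\ref{equiv}) and (\ref{PZ}), $|y_u|\le2$ and $c\le p(u)\le C$. Euler's identity and Proposition~\ref{duality}(ii) give
\begin{equation}\label{euler}
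F(x_u,1)=p(u)+s_0,\qquad F_*(y_u,s_0)\le1+\delta.
\end{equation}

\subsection*{Two preliminary lemmas}
The first lemma is the heart of the proof. At the slope $s_0$, duality forces a positive combination of the two energies to be almost zero.

\begin{tcolorbox}
\begin{lemma}\label{energy}
Assume $\delta\le1/4$. Let $B\subset\Omega$ be a Borel set with $m=\sigma(B)>0$, on which $p$ varies by at most $w$. If $U$ has law $m^{-1}\sigma|_B$, then
\[
\En(x_U,1)+\sup_{u\in B}(p(u)-s_0)^2\le C\Big(\delta+w^2+\frac1m\Big).
\]
\end{lemma}
\end{tcolorbox}
\begin{proof}
Put $V=x_U$, $W=y_U$ and $b=2\E p(U)$, so that $c\le b\le C$. Let $(V',W')$ be an independent copy of $(V,W)$. Abbreviate $\En=\En(V,1)$ and $\En_*=\En_*(W,s_0)$. By (\ref{euler}),
\begin{equation}\label{twomeans}
\E F(V-V',0)=b-\En,\qquad\E F_*(W-W',0)\le1+2\delta-\En_*.
\end{equation}
Let $\zeta=\ip{V-V'}{W-W'}$. Because $\sigma$ is a Bessel measure, $\E\ip Vz^2\le C|z|^2/m$ for every fixed $z$. Therefore $|\E V|^2\le C/m$, and
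\[
\E\zeta=b-2\ip{\E V}{\E W},\qquad\E(\zeta-b)^2\le C(w^2+1/m).
\]
Every real $z$ satisfies $3z-z^2\le2\sqrt{|z|}$; for $z=q^2$ with $q\ge0$ this reads $q(q-1)^2(q+2)\ge0$. Apply it to $z=\zeta/b$. Since $|\zeta|\le F(V-V',0)F_*(W-W',0)$, we obtain
\[
b+\zeta-\frac{(\zeta-b)^2}b\le2\sqrt{b|\zeta|}\le F(V-V',0)+b\,F_*(W-W',0).
\]
Take expectations and use (\ref{twomeans}). The main terms cancel, leaving
\[
\En+b\,\En_*\le C(\delta+w^2+1/m)+2|\E V||\E W|.
\]
The function $\partial_r\psi(\cdot,1)$ is an odd test function of size $C$. By (\ref{equiv}) and (\ref{test}), $|\E W|^2\le C\En$. So the last term is at most $\En/2+C/m$, and
\begin{equation}\label{energies}
\En+\En_*\le C(\delta+w^2+1/m).
\end{equation}

It remains to locate $p$. For $|\tau|\le1/2$, the function
\[
h(r)=\psi(r,s_0+\tau)-\psi(r,s_0)=\int_{s_0}^{s_0+\tau}e^{-r^2/2t^2}\,dt
\]
is a test function of size $C|\tau|$, and $\E h(s_0g)=\sqrt{1+2s_0\tau+\tau^2}-1\le s_0\tau+\tau^2/2$. By (\ref{euler}) and the dual form of (\ref{test}),
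\[
\E F_*(W,s_0+\tau)\le1+\delta+s_0\tau+\tau^2/2+C|\tau|\sqrt{\En_*}.
\]
On the other hand, Proposition~\ref{duality}(i) gives
\[
F_*(y_u,s_0+\tau)\ge\frac{p(u)+s_0+\tau}{(1+\delta)(p(u)+s_0)}\ge1+\frac\tau{p(u)+s_0}-C\delta.
\]
Comparing the two estimates for $\tau=\pm\sqrt\delta$, we find
\[
\Big|\E\frac1{p(U)+s_0}-s_0\Big|\le C\sqrt{\delta+\En_*}.
\]
The function $(p+s_0)^{-1}-s_0=s_0(s_0-p)/(p+s_0)$ varies by at most $2w$ on $B$. Together with (\ref{energies}), this proves the lemma.
\end{proof}

Given $0<\Delta\le1/2$, we say that a property holds for \emph{$\Delta$-most} $u$ if the set of $u\in S^{n-1}$ where it fails has $\sigma$-measure at most $C\Delta^{-2}$. By (\ref{Kbad}), $\Delta$-most $u$ lie in $\Omega$ and satisfy $\ip{Ku}u\le1+\Delta$.

\begin{tcolorbox}
\begin{lemma}\label{marginals}
Suppose that $\sqrt\delta\le\Delta\le1/2$, and let $h$ be a test function of size $L$. Then for $\Delta$-most $u$,
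\[
|F(x_u,1)-\sqrt2|\le C\Delta,\qquad|\E h(\ip{x_u}\xi)-\E h(g)|\le CL\Delta.
\]
\end{lemma}
\end{tcolorbox}
\begin{proof}
Lemma~\ref{energy} gives $|p-s_0|\le C_1(\Delta+w+m^{-1/2})$ on $B$, with an absolute constant $C_1$. Let $\theta\ge3C_1\Delta$. The set $\{u\in\Omega:\theta<|p(u)-s_0|\le2\theta\}$ splits into at most $C$ pieces on which $p$ varies by at most $\theta/(3C_1)$. A piece of measure $m>0$ satisfies $\theta\le2\theta/3+C_1m^{-1/2}$, so $m\le C\theta^{-2}$. Summing over $\theta=3C_1\Delta2^j$, $j\geq0$, shows that $\Delta$-most $u$ lie in
\[
\Omega'=\{u\in\Omega:|p(u)-s_0|\le3C_1\Delta\}.
\]
By (\ref{euler}), this is the first assertion.

If $B\subset\Omega'$ and $\sigma(B)\ge\Delta^{-2}$, then $\En(x_U,1)\le C_2^2\Delta^2$, again by Lemma~\ref{energy}. By (\ref{test}), the mean of $\E h(\ip{x_u}\xi)-\E h(g)$ over $B$ is at most $C_2L\Delta$ in absolute value. Hence the subset of $\Omega'$ where this difference exceeds $C_2L\Delta$ has measure less than $\Delta^{-2}$, and so does the subset where it is below $-C_2L\Delta$.
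\end{proof}

We can now bound the measure of the non-Euclidean directions.

\begin{tcolorbox}
\begin{theorem}\label{counting}
For every balanced bi-$L_1$ norm on $\R^n$, every Bessel measure $\sigma$ and every $0<\eps\le1/2$,
\[
\sigma\big\{u:\ \big|\|u\|-1\big|>\eps\ \text{ or }\ \big|\|u\|_*-1\big|>\eps\big\}\le C\eps^{-2}\log^{5/2}(1/\eps).
\]
\end{theorem}
\end{tcolorbox}
\begin{proof}
We claim that if $\sqrt\delta\le\Delta\le1/2$, then for $\Delta$-most $u$,
\begin{equation}\label{three}
\big|\|u\|-1\big|+\big|\|u\|_*-1\big|+|\lambda(u)-1|\le C\Delta\log^{3/4}(1/\Delta).
\end{equation}
The function $h(r)=\psi(r,1)-\psi(r,0)$ is a test function of size $C$, and $\E h(g)=\sqrt2-1$. The two estimates of Lemma~\ref{marginals} give $F(x_u,0)=1+O(\Delta)$. Since $a=1+O(1/n)$, this means that $\lambda(u)\|u\|=1+O(\Delta)$ for $\Delta$-most $u$.

Next take $h(r)=\min(r^2,R^2)$ with $R=2\sqrt{\log(1/\Delta)}$. It has size $CR^{3/2}$, and $\E h(g)\ge1-C\Delta$. So for $\Delta$-most $u$,
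\[
\lambda(u)^2(1+\Delta)\ge\E\ip{x_u}\xi^2\ge1-C\Delta R^{3/2}.
\]
As $\lambda(u)\geq c$, it follows that $\|u\|\le1+C\Delta R^{3/2}$. Exchanging the roles of the two norms gives the same bound for $\|u\|_*$. The lower bounds follow from $\|u\|\|u\|_*\ge1$, and then the bound for $\lambda(u)$ follows from $\lambda(u)\|u\|=1+O(\Delta)$. This proves (\ref{three}).

Now let $\Delta=c\,\eps\log^{-3/4}(1/\eps)$, with $c$ so small that $\Delta\le1/2$ and the right side of (\ref{three}) is at most $\eps$. If $\delta\le\Delta^2$, the set in the theorem has measure at most $C\Delta^{-2}$. Otherwise $\sigma(S^{n-1})\le n\le C\Delta^{-2}\log(1/\Delta)$.
\end{proof}

Two choices of $\sigma$ give the main result of this section.

\begin{tcolorbox}
\begin{theorem}\label{main}
Let $X$ be a bi-$L_1$ space of finite dimension $n\ge2$.

\smallskip
{\rm(i)} For every $0<\eps\le1/2$ there is a subspace $Y\subset X$ of codimension at most $C\eps^{-2}\log^{5/2}(1/\eps)$, such that $d(Y)\le1+\eps$ and $Y$ is the range of a projection of norm at most $1+\eps$.

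\smallskip
{\rm(ii)} If $X$ is irreducible, then $d(X)\le1+Cn^{-1/2}\log^{5/4}n$.
\end{theorem}
\end{tcolorbox}
\begin{proof}
Choose coordinates as in Lemma~\ref{position}.

(i) Take a maximal orthonormal system of vectors $u$ for which $\|u\|$ or $\|u\|_*$ differs from $1$ by more than $\eps/3$. Theorem~\ref{counting} bounds its cardinality. On its orthogonal complement $Y$, both norms lie between $(1-\eps/3)|\cdot|$ and $(1+\eps/3)|\cdot|$. Hence $d(Y)\le1+\eps$. If $P$ is the orthogonal projection onto $Y$, then $|Pz|^2=\ip z{Pz}\le(1+\eps/3)\|z\||Pz|$, and so $\|Pz\|\le(1+\eps/3)^2\|z\|$.

(ii) Let $u$ be a unit vector, and let $\sigma$ be $n$ times the invariant probability measure on its orbit. By irreducibility $\int v\otimes v\,d\sigma(v)=I$, so $\sigma$ is a Bessel measure. If $\big|\|u\|-1\big|>\eps$ for some $\eps\le1/2$, Theorem~\ref{counting} gives $n\le C\eps^{-2}\log^{5/2}(1/\eps)$. Together with (\ref{equiv}), this shows that $\big|\|u\|-1\big|\le Cn^{-1/2}\log^{5/4}n$ for every $u$, and (ii) follows.
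\end{proof}

\begin{tcolorbox}
\begin{corollary}\label{infinite}
Let $X$ be a bi-$L_1$ Banach space that is the closure of an increasing sequence of finite dimensional $1$-complemented subspaces, for instance a space with a monotone basis. For every $0<\eps\le1/2$ it has a closed subspace $Y$ satisfying {\rm(\ref{intro})}. If $X$ has an infinite $1$-symmetric basis, it is isometric to $\ell_2$.
\end{corollary}
\end{tcolorbox}
\begin{proof}
Let $X_j$ be the given subspaces. Since $X_j^*$ embeds isometrically in $X^*$, each $X_j$ is a bi-$L_1$ space. Let $|\cdot|_j$ be a Euclidean norm for which it is balanced. By (\ref{equiv}), a subsequence of these norms converges pointwise on $\bigcup X_j$, and the limit extends to an equivalent Hilbertian norm $|\cdot|$ on $X$.

Consider a finite orthonormal system of vectors with $\big|\|u\|-1\big|>\eps/3$. By approximation and the Gram--Schmidt process, some $(X_j,|\cdot|_j)$ contains such a system of the same cardinality. Theorem~\ref{counting} bounds this cardinality. As before, let $Y$ be the orthogonal complement of a maximal system.

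Now let $(e_i)$ be a $1$-symmetric basis. As $X$ is reflexive, $e_i\to0$ weakly, so the distance from $e_i$ to $Y$ tends to zero. The span of $e_1,\dots,e_N$ is isometric to that of $e_{i+1},\dots,e_{i+N}$ for all $i$, so its distance to $\ell_2^N$ is at most $1+\eps$. Since $\eps$ and $N$ are arbitrary, the parallelogram law holds in $X$.
\end{proof}

\section{Rotational symmetry and volume}
\subsection{Approximation by rotationally symmetric norms}
Theorem~\ref{main} describes the norm on a large subspace. Test functions that depend on $\xi$ describe it on the whole space.

\begin{tcolorbox}
\begin{theorem}\label{structure}
For every $\eps>0$ there is an integer $k(\eps)$ with the following property. For every $n$ and every balanced bi-$L_1$ norm on $\R^n$, there is an orthogonal projection $P$ of rank at most $k(\eps)$ such that
\[
\Big|\,\|z\|-a\kappa\,\E\big|\ip{Pz}\xi+\ip{z-Pz}G\big|\,\Big|\le\eps\|z\|\qquad(z\in\R^n).
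\]
\end{theorem}
\end{tcolorbox}

The approximating norm equals $aF(Pz,|z-Pz|)$. It is invariant under all orthogonal maps that fix the range of $P$ pointwise. When $P$ has rank one, it is one of the rotationally symmetric norms studied in \cite{Lonke26}.

\begin{proof}
Fix $x\in\R^n$ and $t,b\in[0,1]$. We first show that for every Bessel measure,
\begin{equation}\label{onestep}
\big|F(x+bu,t)-F(x,\sqrt{t^2+b^2})\big|\le\eps
\end{equation}
outside a set of unit vectors $u$ whose measure is bounded in terms of $\eps$ alone. Let $T_R(r)$ be the point of $[-R,R]$ nearest to $r$, so that $|r-T_R(r)|\le r^2/R$. Then $h(r)=\psi(\ip x\xi+bT_R(r),t)$ is a test function of size $C\sqrt R$. If $\sqrt\delta\le\Delta\le1/2$, Lemma~\ref{marginals} and (\ref{three}) bound the left side of (\ref{onestep}), for $\Delta$-most $u$, by
\[
C\big(R^{-1}+\Delta\sqrt R+\Delta\log^{3/4}(1/\Delta)\big).
\]
Choose $R$, and then $\Delta$, to make this at most $\eps$. If $\delta>\Delta^2$, then $n$ itself is bounded in terms of $\eps$, and the claim is trivial.

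Taking a maximal orthonormal system of exceptional vectors, we see that (\ref{onestep}) holds on the unit sphere of a subspace of bounded codimension. The function $F$ is $2$-Lipschitz in $x$ and $1$-Lipschitz in $t$. Letting $(x,t,b)$ run over a finite net, we conclude that every subspace $E$ lies in a subspace $E'$, of dimension bounded in terms of $\dim E$ and $\eps$, such that
\begin{equation}\label{enlarge}
\big|F(x+y,t)-F(x,\sqrt{t^2+|y|^2})\big|\le2\eps
\end{equation}
whenever $x\in E$, $y\perp E'$ and $|x|,|y|,t\in[0,1]$.

We finish with the pigeonhole argument familiar from regularity lemmas. Put $E_0=\{0\}$, $E_{j+1}=E_j'$ and $N=\lceil\eps^{-2}\rceil$, and let $P$ project onto $E_N$. For a unit vector $z$, there is $j<N$ such that its component $v$ in $E_{j+1}\ominus E_j$ satisfies $|v|\le\eps$. Write $Pz=x+v+y$ with $x\in E_j$ and $y\in E_N\ominus E_{j+1}$, and put $t=|z-Pz|$. Dropping $v$ and applying (\ref{enlarge}), we find that both $F(z,0)$ and $F(Pz,t)$ are within $4\eps$ of $F(x,\sqrt{t^2+|y|^2})$. Since $\|z\|\ge1/2$, the theorem follows on replacing $\eps$ by $\eps/16$.
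\end{proof}

\subsection{Volume}
The two ends of (\ref{sandwich}) agree up to $o(1/n)$ as soon as $\sqrt n\rho$ has asymptotically the fourth moment of a Gaussian variable. Lemma~\ref{marginals} supplies the lower bound that is needed.

\begin{tcolorbox}
\begin{theorem}\label{volume}
Let $X$ be $\R^n$ with a balanced bi-$L_1$ norm, and let $Z$ be its unit ball. Then
\[
\frac{\vol(Z)\vol(Z^\circ)}{\vol(B_2^n)^2}\ge1-Cn^{-1/4},\qquad
\frac{\vol(Z\,\triangle\,B_2^n)}{\vol(B_2^n)}\le Cn^{-1/8},
\]
and $d(X)\le\pi/2+Cn^{-1/8}$.
\end{theorem}
\end{tcolorbox}
\begin{proof}
By (\ref{equiv}) we may assume that $n$ is large. Let $\sigma$ be $2n/3$ times the law of $\eta/\sqrt n$. It is a Bessel measure, because $K\le\frac32I$. Take $\Delta=n^{-1/3}$ and $h(r)=\min(r^4,R^4)$ with $R=2\sqrt{\log n}$. This test function has size $CR^{7/2}$, and $\E h(g)\ge3-C/n$. By Lemma~\ref{marginals} and (\ref{three}), with probability at least $1-Cn^{-1/3}$ the vector $u=\eta/\sqrt n$ satisfies $\E_\xi\ip u\xi^4\ge3-Cn^{-1/4}$. Hence $n^2\E\rho^4\ge3-Cn^{-1/4}$, and (\ref{sandwich}) gives
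\[
1+\frac1{2n}+\frac{|K-I|^2}n-Cn^{-5/4}\le a^{-2}\le\frac n{(\E|G|)^2}\le1+\frac1{2n}+\frac1{n^2}.
\]
It follows that $|K-I|\le Cn^{-1/8}$. Both norms are therefore at most $\kappa(1+Cn^{-1/8})|\cdot|$, which gives the bound on $d(X)$.

It also follows that $M=a\sqrt n/\E|G|$ is at most $1+Cn^{-5/4}$. This number is the mean of each of the two norms over the sphere. Put $q(\theta)=\|\theta\|^{-n}$, and integrate with respect to the uniform probability on $S^{n-1}$. Then $\int q=\vol(Z)/\vol(B_2^n)$, and by Jensen's inequality
\[
\log\int q\ge\int\log q\ge-n\log M\ge-Cn^{-1/4}.
\]
The same holds for $Z^\circ$, which proves the first assertion. The Blaschke--Santal\'o inequality $\vol(Z)\vol(Z^\circ)\le\vol(B_2^n)^2$ now gives $\int q\le1+Cn^{-1/4}$. Therefore
\[
\int(\sqrt q-1)^2\le\int(q-1-\log q)\le Cn^{-1/4}.
\]
By Cauchy--Schwarz, $\vol(Z\triangle B_2^n)/\vol(B_2^n)=\int|q-1|\le Cn^{-1/8}$.
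\end{proof}

\section{A symmetric example}
We shall construct a bi-$L_1$ norm whose restriction to the sphere is approximately $1+cn^{-1/2}\sum x_j^4$. As in \cite{Schneider}, the plan is to show that the generating densities of a perturbed Euclidean norm and of its dual stay close to a constant. To do this uniformly in $n$, we replace spherical harmonics by a Banach algebra inside which the dual norm can be computed.

\subsection{An algebra of cosine transforms}
Let $\mathcal V$ denote any of the spaces $(\C^n)^{\otimes d}$, $d\ge0$. By a \emph{Laplace transform} we mean a function $h(x)=\int e^{\ip vx}d\mu(v)$, where $\mu$ is a compactly supported $\mathcal V$-valued measure on $\R^n$. For $\tau\ge0$, put
\[
h^\tau(y)=\int e^{\tau|v|^2/2+i\ip vy}\,d\mu(v),\qquad[h]_\tau=\sup_{y\in\R^n}|h^\tau(y)|.
\]
A dot stands for any bilinear map of norm at most one between such spaces, for example a product with a scalar or a contraction with a vector.

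\begin{tcolorbox}
\begin{lemma}\label{rules}
For $r,\tau,t>0$ and $0<b<1$:

\smallskip
{\rm(i)} $[h(r\,\cdot)]_\tau=[h]_{r^2\tau}$.

{\rm(ii)} $[h_1\cdot h_2]_\tau\le[h_1]_{\tau/b}\,[h_2]_{\tau/(1-b)}$.

{\rm(iii)} $[\nabla^dh]_\tau\le\sqrt{d!}\,t^{-d/2}[h]_{\tau+t}$, if $h$ is scalar.

{\rm(iv)} $|h(z)|\le e^{|z|^2/2\tau}[h]_\tau$ for $z\in\C^n$.

\smallskip
The first three statements also hold for $\tau=0$.
\end{lemma}
\end{tcolorbox}
\begin{proof}
Part (i) is immediate. For (ii), let $\alpha^2=(1-b)/b$. The identity
\[
\frac{|v_1|^2}b+\frac{|v_2|^2}{1-b}-|v_1+v_2|^2=|\alpha v_1-\alpha^{-1}v_2|^2
\]
shows that
\[
(h_1\cdot h_2)^\tau(y)=\E\,h_1^{\tau/b}(y+\alpha\sqrt\tau G)\cdot h_2^{\tau/(1-b)}(y-\alpha^{-1}\sqrt\tau G).
\]
For (iii), note that $(\nabla^dh)^\tau=(-i)^d\nabla^d(h^\tau)$ and $h^\tau(y)=\E h^{\tau+t}(y+\sqrt tG)$. Apply Parseval's identity for Hermite expansions, $\E|\phi(G)|^2=\sum_d|\E\nabla^d\phi(G)|^2/d!$, to $\phi=h^{\tau+t}(y+\sqrt t\,\cdot)$. Part (iv) follows from
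\[
h(x+iy)=e^{|x|^2/2\tau}\,\E\,h^\tau(y+\sqrt\tau G)e^{-i\ip xG/\sqrt\tau}.\qedhere
\]
\end{proof}

Let $A>0$ be a small and $\Lambda\ge2$ a large absolute constant, both to be fixed in the next lemma. Call a Laplace transform \emph{admissible} if $[h]_\tau\le e^{A\tau^4}$ for all $\tau\ge0$. Part (iv), with $\tau=A^{-1/5}|z|^{2/5}$, then gives $|h(z)|\le\exp(\frac32A^{1/5}|z|^{8/5})$. So if $A$ is small enough,
\begin{equation}\label{growth}
|h(t^{5/8}z)|\le e^{t/2}\qquad(t\ge0,\ |z|\le2).
\end{equation}

For real $m\ge1$, let $\Theta_m$ have the density $t^{m-1}e^{-t}/\Gamma(m)$ on $(0,\infty)$. An \emph{atom of order $m$} is a function on $S^{n-1}$ of the form
\[
u(x)=\E\,h(\Theta_m^{5/8}x),\qquad h\text{ admissible}.
\]
By (\ref{growth}), $|u|\le2^m$. Let $\Alg(\mathcal V)$ consist of all sums $u=\sum_ja_ju_j$, where $a_j\in\C$, $u_j$ is a $\mathcal V$-valued atom of order $m_j$, and $\sum|a_j|\Lambda^{m_j}<\infty$. Let $\|u\|_\Alg$ be the infimum of the last sum over all representations. This norm dominates the supremum norm. Absolutely convergent series converge in it, so $\Alg(\mathcal V)$ is a Banach space.

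\begin{tcolorbox}
\begin{lemma}\label{algebra}
The constants $A$ and $\Lambda$ can be chosen, independently of $n$, so that:

\smallskip
{\rm(i)} $\|u_1\cdot u_2\|_\Alg\le\|u_1\|_\Alg\|u_2\|_\Alg$.

\smallskip
{\rm(ii)} For every real even $u\in\Alg(\C)$ there is a real Borel function $\omega$ on $\R^n$, with $\sup|\omega|\le2\|u\|_\Alg$, such that
\[
u(x)=\kappa\,\E\,\omega(G)|\ip xG|\qquad(x\in S^{n-1}).
\]
\end{lemma}
\end{tcolorbox}
\begin{proof}
(i) It suffices to show that a product of atoms of orders $m$ and $m'$ is an atom of order $m+m'$. An independent pair $(\Theta_m,\Theta_{m'})$ has the law of $(b\Theta_{m+m'},(1-b)\Theta_{m+m'})$, where $b$ is an independent beta variable. So the product equals $\E h(\Theta_{m+m'}^{5/8}x)$, where
\[
h(x)=\E_b\,h_1(b^{5/8}x)\cdot h_2((1-b)^{5/8}x).
\]
This is a Laplace transform, and by Lemma~\ref{rules},
\[
[h]_\tau\le\E_b\,[h_1]_{b^{1/4}\tau}[h_2]_{(1-b)^{1/4}\tau}\le e^{A\tau^4}.
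\]

(ii) The even part of an admissible function is admissible, and at the end we may replace $\omega$ by its real part. So it suffices to represent an atom $u$ of order $m$, with $h$ even, by a complex $\omega$ bounded by $\Lambda^m$. Let $h_{2l}$ be the homogeneous part of $h$ of degree $2l$. Then
\begin{equation}\label{atomseries}
u(x)=\sum_{l\ge0}\frac{\Gamma(m+5l/4)}{\Gamma(m)}\,h_{2l}(x).
\end{equation}
The Hermite expansion of $|g|$ gives, for real $z$,
\[
\kappa\,\E\,e^{z^2/2+izg}|g|=-\frac1{2\sqrt\pi}\sum_{l\ge0}2^l\,\Gamma(l-\tfrac12)\frac{z^{2l}}{(2l)!}.
\]
Put $z=\sqrt\tau\ip vx$ and integrate with respect to $\mu$. For $|x|=1$ we obtain
\begin{equation}\label{cosine}
\kappa\,\E\,h^\tau(\sqrt\tau G)|\ip xG|=-\frac1{2\sqrt\pi}\sum_{l\ge0}(2\tau)^l\,\Gamma(l-\tfrac12)\,h_{2l}(x).
\end{equation}
To turn (\ref{cosine}) into (\ref{atomseries}), we need a function of $\tau$ whose Mellin transform is
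\[
M(s)=-2\sqrt\pi\,\frac{\Gamma(m+5s/4)}{2^s\,\Gamma(m)\Gamma(s-\frac12)}
=-2\sqrt\pi\,\frac{(s^2-\frac14)\,\Gamma(m+5s/4)}{2^s\,\Gamma(m)\Gamma(s+\frac32)}.
\]
This is holomorphic on $\operatorname{Re}s\ge-\frac12$. We use two inequalities:
\[
\begin{aligned}
|\Gamma(\alpha+i\beta)|&\le e^{-\vartheta|\beta|}(\cos\vartheta)^{-\alpha}\,\Gamma(\alpha)&&(\alpha>0,\ 0\le\vartheta<\pi/2),\\
|\Gamma(\alpha+i\beta)|&\ge e^{-\pi|\beta|/2}\,\Gamma(\alpha)&&(\alpha\ge\tfrac12).
\end{aligned}
\]
The first follows by rotating the contour in Euler's integral, and the second from (\cite{DLMF}, 5.6.7). With $\vartheta=9\pi/20$, they give the factor $e^{-\pi|\beta|/16}$ in the bound for $|M(\alpha+i\beta)|$. The ratio $\Gamma(m+5\alpha/4)/\Gamma(m)=\E\Theta_m^{5\alpha/4}$ is at most $C$ for $-\frac12\le\alpha\le0$. For $\alpha>0$ it is at most $2^m\alpha^{5\alpha/4}$, since $t^{5\alpha/4}\le\alpha^{5\alpha/4}e^{t/2}$. By Stirling's formula,
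\[
\int_\R|M(\alpha+i\beta)|\,d\beta\le C^{m+|\alpha|}(1+|\alpha|)^{|\alpha|/4}\qquad(\alpha\ge-\tfrac12).
\]
By Cauchy's theorem, $\varphi(\tau)=\frac1{2\pi}\int M(\alpha+i\beta)\tau^{-\alpha-i\beta}d\beta$ does not depend on $\alpha\ge-\frac12$. The choices $\alpha=-\frac12$, $\alpha=0$ and, for large $\tau$, $\alpha=c\tau^4$ show that
\[
|\varphi(\tau)|\le C^m\min(\sqrt\tau,\,e^{-c_1\tau^4})
\]
with an absolute constant $c_1>0$. By Mellin inversion, $\int_0^\infty\tau^l\varphi(\tau)\,d\tau/\tau=M(l)$ for $l\ge0$. Fix $A\le c_1/2$ for which (\ref{growth}) holds, and put
\[
\omega(y)=\int_0^\infty h^\tau(\sqrt\tau y)\,\varphi(\tau)\,\frac{d\tau}\tau.
\]
Then $|\omega|\le\Lambda^m$ for a suitable absolute constant $\Lambda\geq2$. Since $\mu$ has compact support, the sum of the absolute values of the terms in (\ref{cosine}) grows at most exponentially in $\tau$. We may therefore integrate term by term, and the result is (\ref{atomseries}).
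\end{proof}

\subsection{Calculation of the dual norm}

\begin{tcolorbox}
\begin{proposition}\label{perturbation}
There is an absolute constant $\eps_0>0$ with the following property. Let $h$ be an even scalar Laplace transform, real on $\R^n$, with $[h]_\tau\le e^{A\tau^4/8}$ for all $\tau\geq0$. Put $w(x)=\E h(\Theta_1^{5/8}x)$. Then for $0\le\eps\le\eps_0$,
\[
f(x)=|x|\exp\big(\eps\,w(x/|x|)\big)
\]
is a bi-$L_1$ norm on $\R^n$.
\end{proposition}
\end{tcolorbox}
\begin{proof}
On the sphere, $\|f-1\|_\Alg\le e^{\eps\Lambda}-1$. By Lemma~\ref{algebra}, for small $\eps$ we have $f(x)=\kappa\E(1+\omega(G))|\ip xG|$ with $|\omega|\le\frac12$. So $f$ is the norm of an $L_1$-subspace. It suffices to prove that the dual norm $f_*$ satisfies $\|f_*-1\|_\Alg\le C\eps$.

Fix $y\in S^{n-1}$, and let $x$ maximize $\ip xy e^{-\eps w(x)}$ on the sphere. Put $\nu=\ip xy>0$ and $Nw(x)=\ip x{\nabla w(x)}$. The Lagrange condition is
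\[
y/\nu=\eps\nabla w(x)+(1-\eps Nw(x))\,x.
\]
Taking Euclidean norms determines $\nu$. We find that $x=(1-z)^{-5/8}(y+k)$, where
\begin{equation}\label{fixed}
\begin{gathered}
z=1-\big(\nu(1-\eps Nw(x))\big)^{8/5},\qquad k=-\eps\nu\nabla w(x),\\
\nu=\big(1+\eps^2\,\nabla w(x)\cdot\nabla w(x)-\eps^2Nw(x)^2\big)^{-1/2}.
\end{gathered}
\end{equation}
By (\ref{growth}) and Cauchy's estimate, $|\nabla w|\le C$ on the sphere, so $|z|+|k|\le C\eps$. We shall solve (\ref{fixed}) for $(z,k)$ inside the algebra.

For small $z$ and $k$, a change of variable gives
\[
w\big((1-z)^{-5/8}(y+k)\big)=(1-z)\int_0^\infty h(t^{5/8}(y+k))\,e^{zt}e^{-t}\,dt.
\]
By (\ref{growth}), the integral is holomorphic for $|z|<\frac12$, $|k|<1$. Its Taylor series is $\sum_{j,d\ge0}z^j\,T_{j,d}(y)\cdot k^{\otimes d}$, where
\[
T_{j,d}(y)=\frac{\Gamma(m)}{j!\,d!}\,\E\,(\nabla^dh)(\Theta_m^{5/8}y),\qquad m=1+j+5d/8.
\]
For $d\geq1$, apply Lemma~\ref{rules}(iii) with $t=d^{1/4}$. Since $(\tau+t)^4\le8(\tau^4+d)$, we get
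\[
[\nabla^dh]_\tau\le e^{Ad}(d!)^{3/8}e^{A\tau^4},
\]
which also holds for $d=0$. Moreover, $\Gamma(m)\le C^{j+d}j!\,(d!)^{5/8}$. Hence
\[
\|T_{j,d}\|_\Alg\le C^{1+j+d}.
\]
With $x=(1-z)^{-5/8}(y+k)$, the derivatives of $w(x)$ with respect to $k$ and $z$ are $(1-z)^{-5/8}\nabla w(x)$ and $\frac58(1-z)^{-1}Nw(x)$. Thus each of $w(x)$, $\nabla w(x)$ and $Nw(x)$ is a power series in $(z,k)$, whose coefficient of bidegree $(j,d)$ has norm at most $C^{1+j+d}$ in $\Alg$.

By Lemma~\ref{algebra}(i), these three series define maps on a ball of absolute radius $r_0$ in $\Alg(\C)\times\Alg(\C^n)$, with values and Lipschitz constants bounded by $C$. Substitute them into the right sides of (\ref{fixed}), expanding the powers in binomial series. For small $\eps$, the resulting map of $(z,k)$ has values and Lipschitz constant bounded by $C\eps$. So it has a fixed point in that ball.

For each $y$, the same estimates make the numerical system (\ref{fixed}) a contraction of the ball of radius $r_0$ in $\C\times\C^n$. Evaluation at $y$ is contractive and multiplicative. By uniqueness, the value of the fixed point at $y$ is therefore the pair $(z,k)$ obtained from the maximizer. It follows that $w(x)$ and $\nu-1$, as functions of $y$, have norms at most $C$ and $C\eps^2$ in $\Alg$. Since $f_*(y)=\nu e^{-\eps w(x)}$, we conclude that $\|f_*-1\|_\Alg\le C\eps$.
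\end{proof}

\begin{tcolorbox}
\begin{theorem}\label{sharp}
For every $n\ge2$ there is a bi-$L_1$ norm on $\R^n$, invariant under permutations and sign changes of the coordinates, such that every subspace $Y$ of codimension at most $cn$ satisfies
\[
d(Y)\ge1+\frac c{\sqrt n}.
\]
In particular, for small $\eps$ the codimension in {\rm(\ref{intro})} can be forced to exceed $c\,\eps^{-2}$.
\end{theorem}
\end{tcolorbox}
\begin{proof}
Consider the one dimensional Laplace transform
\[
\beta(x)=1+\tfrac i2\sinh^4x-\tfrac12\sinh^8x.
\]
We claim that $[\beta]_\tau\le e^{C\tau^4}$. For $\tau\ge1$ this follows from $[\beta]_\tau\le Ce^{32\tau}$. For $\tau\le1$, write
\[
\beta^\tau(y)=\sum_{j\ge0}\frac{(-\tau/2)^j}{j!}\frac{d^{2j}}{dy^{2j}}\Big(1+\tfrac i2\sin^4y-\tfrac12\sin^8y\Big).
\]
Put $q=|\sin y|$. For $l=4,8$ and $2j\le l$, the derivative of order $2j$ of $\sin^ly$ is $O(q^{l-2j})$. All derivatives of order $2j$ are $O(8^{2j})$. Hence
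\[
\operatorname{Im}\beta^\tau=\tfrac12q^4+O(\tau q^2+\tau^2),\qquad
\operatorname{Re}\beta^\tau=1-\tfrac12q^8+O(\tau q^6+\tau^4).
\]
Therefore $|\beta^\tau|^2\le1-\frac12q^8+C(\tau q^6+\tau^4)\le1+C'\tau^4$, which proves the claim.

Let $\theta=\gamma n^{-1/8}$, with a small absolute constant $\gamma$, and let $h$ be the Laplace transform given on $\R^n$ by
\[
h(x)=\operatorname{Im}\prod_{j=1}^n\beta(\theta x_j).
\]
The claim also holds when $i$ is replaced by $-i$ in the definition of $\beta$. So
\[
[h]_\tau\le\exp(Cn\theta^8\tau^4)\le e^{A\tau^4/8}.
\]
Proposition~\ref{perturbation}, with $\eps=\eps_0$, gives a bi-$L_1$ norm $f$ with the required symmetries.

Put $Q(x)=\sum x_j^4$. For $|x|=1$ and $r=t^{5/8}$ we have
\[
\big|h(rx)-\tfrac12r^4\theta^4Q(x)\big|\le Cr^6\theta^6e^{t/2}.
\]
This follows by expanding the product if $r\theta\le1$, and from (\ref{growth}) otherwise. Integration gives $w(x)=\frac12\Gamma(\frac72)\theta^4(Q(x)+O(\theta^2))$. If $\gamma$ is small enough, then on the sphere
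\[
\big|\log f(x)-\eps_nQ(x)\big|\le\frac{\eps_n}{100},\qquad\text{where }\eps_n=\tfrac12\Gamma(\tfrac72)\,\eps_0\gamma^4n^{-1/2}.
\]

Let $Y$ have codimension at most $cn$. The squared distances of $e_1,\dots,e_n$ to $Y$ add up to the codimension, so two of these vectors are within $\sqrt{2c}$ of $Y$. Project them onto $Y$ and orthonormalize. If $c$ is small, we get orthonormal $u,v\in Y$ with $Q(u),Q(v)\ge0.9$, while $Q\le0.6$ at $u_\pm=(u\pm v)/\sqrt2$. By the parallelogram law,
\[
d(Y)^2\ge\frac{f(u)^2+f(v)^2}{f(u_+)^2+f(u_-)^2}\ge e^{\eps_n/2}.
\]
For the last assertion, take the largest $n$ with $c/\sqrt n>\eps$.
\end{proof}

\subsubsection*{Comment}
Three points are left open. We do not know whether the logarithms in Theorem~\ref{main} are needed. We do not know the asymptotic value of the largest distance $d(X)$ in dimension $n$; by \cite{RZ} and Theorem~\ref{volume} it lies between $1.09$ and $\pi/2+o(1)$. Finally, we have not removed the hypothesis on projections from Corollary~\ref{infinite}. Section~1 uses a Gaussian vector that is isotropic on the whole space, and this has no direct counterpart in infinite dimensions.

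\end{document}
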